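\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\setlist{nolistsep}
\setlist[enumerate]{label=(\roman*),leftmargin=*}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Conjecture}[Theorem]{Conjecture}
\newtheorem{Maintheorem}{Theorem}
\renewcommand{\theMaintheorem}{\Alph{Maintheorem}}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Hardy}{\mathcal H}
\newcommand{\Hpol}{\mathcal H_{\mathrm{pol}}}
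\newcommand{\B}{\mathcal B}
\newcommand{\M}{\mathcal M}
\newcommand{\Poly}{\mathcal P}
\newcommand{\g}{\mathfrak g}
\newcommand{\ff}{\mathbf f}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}

\title{\bfseries Leibman's equidistribution criterion holds for all Hardy sequences of polynomial growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Let $X=G/\Gamma$ be a nilmanifold, let $a_1,\ldots,a_k\in G$, and let $f_1,\ldots,f_k$ be functions of polynomial growth from a Hardy field. With no commutativity assumption on the $a_i$ and no further assumption on the $f_i$, we prove that
\begin{itemize}
\item for connected $X$, the sequence $a_1^{f_1(n)}\cdots a_k^{f_k(n)}\Gamma$ is uniformly distributed if and only if its projection to the maximal factor torus is, which settles a conjecture of Frantzikinakis; and
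\item this sequence accumulates on a finite union of sub-nilmanifolds, and is uniformly distributed in them along progressions whenever its averages converge.
\end{itemize}
Both results hold for Ces\`aro averages and for weighted averages. We also determine exactly which $f_1,\ldots,f_k$ give convergence for all commuting $a_1,\ldots,a_k$, and we disprove the conjecture that convergence for rotations implies convergence of multiple ergodic averages along Hardy sequences.
\end{abstract}

{\small\tableofcontents}

\section{Introduction}

Through the structure theory of Host and Kra \cite{HK05}, many questions about multiple ergodic averages become questions about the distribution of an orbit in a nilmanifold. For orbits along polynomials these were answered by Leibman \cite{Lei05a}. For orbits along functions from a Hardy field there are results of Frantzikinakis \cite{Fra09}, Richter \cite{Ric23} and Tsinas \cite{Tsi24}. All of them concern commuting translations, and all of them either restrict the functions or weaken the method of averaging. In this article we remove these restrictions. The main results are Theorems \ref{A}, \ref{B}, \ref{C} and \ref{D}.

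A \emph{nilmanifold} is a quotient $X=G/\Gamma$ of a nilpotent Lie group $G$ by a \emph{lattice}, that is, a discrete cocompact subgroup. Unless we say otherwise, the identity component $G^\circ$ is simply connected, so that $a^t$ is defined for $a\in G^\circ$ and $t\in\R$. A \emph{sub-nilmanifold} is a closed orbit $Y=Hx$ of a closed subgroup $H$, and $\mu_Y$ denotes its $H$-invariant probability measure. A sequence $(x_n)$ in $X$ is \emph{uniformly distributed} in $Y$ if
\[
\lim_{N\to\infty}\frac1N\sum_{n=1}^N F(x_n)=\int F\,d\mu_Y\qquad\text{for all }F\in C(X).
\]
It is \emph{well distributed} if the same holds along every sequence of intervals whose lengths tend to infinity. If $X$ is connected, its \emph{maximal factor torus} is $[G^\circ,G^\circ]\backslash X$, and $\vartheta$ denotes the projection onto it.

A \emph{Hardy field} $\Hardy$ is a field of germs at $+\infty$ of real functions that is closed under differentiation. The standard example is the field $\mathcal{LE}$ of logarithmico-exponential functions. We write $f\prec g$ if $f/g\to0$, and $f\ll g$ if eventually $|f|\le C|g|$. We say that $f$ has \emph{polynomial growth} if $f\ll t^d$ for some $d$. Finitely many undefined terms of a sequence are always ignored, and $e(x)=e^{2\pi ix}$.

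\begin{Definition}
A \emph{Hardy sequence} in $G$ is a sequence
\begin{equation}\label{v}
v(n)=a_1^{f_1(n)}\cdots a_k^{f_k(n)},
\end{equation}
where $a_1,\ldots,a_k\in G$, the functions $f_1,\ldots,f_k\in\Hardy$ have polynomial growth, and for each $i$ either $a_i\in G^\circ$ or $f_i$ is an integer-valued polynomial.
\end{Definition}

The last requirement makes the powers meaningful. The condition $f_i(\N)\subset\mathsf{dom}(a_i)$ used in \cite{Ric23} reduces to it when $a_i$ is replaced by a root \cite[Lemma A.2]{Ric23}. Two cases are classical.

\begin{Theorem}[Leibman {\cite[Theorems B and C]{Lei05a}}]\label{leib}
Suppose that all $f_i$ in \eqref{v} are integer-valued polynomials.
\begin{enumerate}
\item If $X$ is connected, then $(v(n)\Gamma)$ is uniformly distributed in $X$ if and only if $(\vartheta(v(n)\Gamma))$ is uniformly distributed in the maximal factor torus.
\item There are a closed connected subgroup $H$ and sub-nilmanifolds $Y_r=Hx_r$, $0\le r<q$, such that $(v(qn+r)\Gamma)$ is uniformly distributed in $Y_r$ for each $r$.
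\end{enumerate}
\end{Theorem}

\begin{Theorem}[Boshernitzan {\cite[Theorem 1.3]{Bos94}}]\label{bosh}
Let $f\in\Hardy$ have polynomial growth. Then $(f(n))$ is uniformly distributed mod $1$ if and only if $f-p\succ\log t$ for all $p\in\Q[t]$.
\end{Theorem}

Frantzikinakis predicted that the same logarithmic condition suffices on nilmanifolds.

\begin{Conjecture}[{\cite[p.~357]{Fra09}, \cite[Conjecture 1]{Tsi24}}]\label{conj1}
Let $f_1,\ldots,f_k\in\Hardy$ have polynomial growth, and suppose that $f-p\succ\log t$ for every non-trivial real linear combination $f$ of them and every $p\in\Z[t]$. Then for every nilmanifold $X=G/\Gamma$ and all $a_i\in G$, $x_i\in X$, the sequence $(a_1^{\fl{f_1(n)}}x_1,\ldots,a_k^{\fl{f_k(n)}}x_k)$ is uniformly distributed in $\overline{a_1^\Z x_1}\times\cdots\times\overline{a_k^\Z x_k}$.
\end{Conjecture}

He proved this for $k=1$, and for functions of different growth with $t^{d_i}\log t\prec f_i\prec t^{d_i+1}$. Richter \cite[Theorems A and B]{Ric23} extended both parts of Theorem \ref{leib} to Hardy sequences in which the $a_i$ commute and the $f_i$ have the following property.
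\begin{quote}
\textbf{Property (P):} If $f=c_1f_1^{(n_1)}+\cdots+c_kf_k^{(n_k)}$ with $c_i\in\R$ and $n_i\ge0$, and if $p\in\R[t]$, then $f-p\ll1$ or $f-p\succ\log t$.
\end{quote}
Without Property (P) he obtained these conclusions for some weighted average, which depends on the $f_i$ \cite[Theorems C and D]{Ric23}. Tsinas \cite[Theorem 1.1]{Tsi24} proved Conjecture \ref{conj1} with $t^\varepsilon$ in place of $\log t$. He points out that his theorem does not apply to the pair $(\log^2t,\,t\log t)$, and this pair also fails Property (P).

We treat Ces\`aro averages and weighted averages together.

\begin{Definition}
A \emph{weight} is a function $W\in\Hardy$ with $W\to+\infty$ and $W'/W\to0$. The \emph{$W$-average} of a bounded sequence $\phi$ is
\[
\E^W\phi(n)=\lim_{N\to\infty}\frac1{W(N)}\sum_{n\le N}\big(W(n+1)-W(n)\big)\phi(n),
\]
if the limit exists. A sequence $(x_n)$ is \emph{$W$-uniformly distributed} in $Y$ if $\E^WF(x_n)=\int F\,d\mu_Y$ for all $F\in C(X)$. It is so \emph{along the progression} $m\N+j$ if $\E^W1_{m\N+j}(n)F(x_n)=\frac1m\int F\,d\mu_Y$ for all $F\in C(X)$.
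\end{Definition}

The weight $W=t$ gives Ces\`aro averages and $W=\log t$ gives logarithmic averages. Weights such as $e^{\sqrt t}$ correspond to averages over short intervals. Our first result says that Leibman's criterion needs no hypothesis.

\begin{Maintheorem}\label{A}
Let $X=G/\Gamma$ be a connected nilmanifold, $v$ any Hardy sequence in $G$, and $W$ any weight, for instance $W(t)=t$. The following are equivalent:
\begin{enumerate}
\item $(v(n)\Gamma)$ is $W$-uniformly distributed in $X$.
\item $(\vartheta(v(n)\Gamma))$ is $W$-uniformly distributed in the maximal factor torus.
\item $(v(n)\Gamma)$ is $W$-uniformly distributed in $X$ along every progression.
\end{enumerate}
Moreover, $(v(n)\Gamma)$ is well distributed, or dense, if and only if $(\vartheta(v(n)\Gamma))$ is.
\end{Maintheorem}

Polynomial growth cannot be relaxed to growth $t^{\log\cdots\log t}$, however many logarithms are taken; see Proposition \ref{sharp}. Theorem \ref{A} has the following consequence, which gives Conjecture \ref{conj1} when applied to $X^k$.

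\begin{Corollary}\label{cor}
Let $f_1,\ldots,f_k$ be as in Conjecture \ref{conj1}. Let $X=G/\Gamma$ be a nilmanifold, with $G^\circ$ not necessarily simply connected, let $x\in X$, and let $a_1,\ldots,a_k\in G$ commute. Then $(a_1^{\fl{f_1(n)}}\cdots a_k^{\fl{f_k(n)}}x)$ is uniformly distributed in $\overline{a_1^\Z\cdots a_k^\Z x}$. If $G$ is connected and simply connected, then $(a_1^{f_1(n)}\cdots a_k^{f_k(n)}x)$ is uniformly distributed in $\overline{a_1^\R\cdots a_k^\R x}$.
\end{Corollary}

Part (ii) of Theorem \ref{leib} cannot hold for all Hardy sequences, because the averages of $e(\log n)$ diverge. Divergence turns out to be the only obstruction, and it sets in at a sharp threshold.

\begin{Maintheorem}\label{B}
Let $X=G/\Gamma$ be a nilmanifold and $v$ any Hardy sequence in $G$. There are a closed connected subgroup $H$, sub-nilmanifolds $Y_r=Hx_r$ for $0\le r<q$, and a weight $\lambda\ll t$, such that $Y_r$ is the set of accumulation points of $(v(qn+r)\Gamma)$, and such that for every weight $W$ the following are equivalent:
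\begin{enumerate}
\item $\E^WF(v(n)\Gamma)$ exists for every $F\in C(X)$.
\item For each $r$, the sequence $(v(n)\Gamma)$ is $W$-uniformly distributed in $Y_r$ along every progression contained in $q\N+r$.
\end{enumerate}
If $W\ll t$, then these conditions hold if and only if $\log W\prec\lambda$.
\end{Maintheorem}

For commuting translations we can say exactly what should replace Property (P). Let $\M=\M(f_1,\ldots,f_k)$ be the smallest real vector subspace of $\Hardy$ that contains $f_1,\ldots,f_k$ and all bounded elements of $\Hardy$, and for which $\M\cap\Q[t]$ is closed under multiplication.
\begin{quote}
\textbf{Property (Q$_W$):} If $f\in\M$ and $p\in\Q[t]$, then $f-p\ll1$ or $f-p\succ\log W$.
\end{quote}
For $W=t$ we call this Property (Q).

\begin{Maintheorem}\label{C}
Let $f_1,\ldots,f_k\in\Hardy$ have polynomial growth and let $W\ll t$ be a weight. The following are equivalent:
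\begin{enumerate}
\item $f_1,\ldots,f_k$ have Property (Q$_W$).
\item For every nilmanifold $G/\Gamma$ and every Hardy sequence \eqref{v} with these exponents and with commuting $a_1,\ldots,a_k$, conditions (i) and (ii) of Theorem \ref{B} hold.
\end{enumerate}
\end{Maintheorem}

Every element of $\M$ is the sum of a linear combination of the $f_i$, a polynomial and a bounded function. Hence (Q) already follows from the case $n_1=\cdots=n_k=0$ of (P). It also holds if every linear combination $f$ of the $f_i$ is either bounded or satisfies $f-p\succ\log t$ for all $p\in\Q[t]$, since then $\M\cap\Q[t]=\Q$. This is the hypothesis of \cite[Theorem 1.2]{Tsi24}, with $\log t$ in place of $t^\varepsilon$. The pair $(t^2,\,t+\sqrt2\,t^3+\log t)$ satisfies neither hypothesis but has Property (Q), whereas $(t^2,\,t+\sqrt2\,t^4+\log t)$ does not have it.

Commutativity is needed in Theorem \ref{C}. In the Heisenberg group we have $a^fb^ga^{-f}b^{-g}=[a,b]^{\log t}$ for $f=\sqrt t$ and $g=(\log t)/\sqrt t$, although these exponents have Property (P).

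Our proofs use neither van der Corput's lemma, as in \cite{Ric23}, nor the quantitative theorem of Green and Tao \cite{GT12}, as in \cite{Fra09,Tsi24}. We show instead that the local limiting distributions of a Hardy sequence are always algebraic, even when its averages diverge (Theorem \ref{E}). Several ingredients have a history. Taylor expansion of Hardy functions is central to \cite{Fra09,Tsi24}. The lifting of polynomial orbits to linear ones goes back to Furstenberg and Leibman; see \cite{Lei05a} and \cite[Appendix C]{GTZ12}. Our factorizations are modelled on the one in \cite{GT12}. The principle that limit measures of a fast curve are invariant in its tangent direction is familiar from \cite{Sha94,KSS18}. Related results for o-minimal curves in continuous time are in \cite{PS21,BSX24}.

\subsection{Applications to multiple ergodic averages}

Let $T$ be an invertible measure preserving transformation of a probability space, let $F_1,\ldots,F_k$ be bounded measurable functions, and consider
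\begin{equation}\label{mea}
\frac1N\sum_{n=1}^N T^{\fl{f_1(n)}}F_1\cdots T^{\fl{f_k(n)}}F_k .
\end{equation}
Convergence theorems for these averages were derived from Richter's results in \cite{BMR24}, and from Tsinas's results in \cite[Theorem 1.3]{Tsi24}. The following revision of \cite[Problem 22]{Fra16} was proposed as the optimal statement.

\begin{Conjecture}[{\cite[Conjecture 2]{Tsi24}}]\label{conj2}
Let $f_1,\ldots,f_k\in\mathcal{LE}$, and suppose that the Ces\`aro averages of $e(\theta_1\fl{f_1(n)}+\cdots+\theta_k\fl{f_k(n)})$ converge for all $\theta_i\in[0,1)$. Then \eqref{mea} converges in $L^2$ for every system, and at every point for nilsystems and continuous $F_i$.
\end{Conjecture}

\begin{Maintheorem}\label{D}
\leavevmode
\begin{enumerate}
\item Let $f_1,\ldots,f_k\in\Hardy$ have polynomial growth and Property (Q). Then \eqref{mea} converges at every point for nilsystems and continuous $F_i$. If $\Hardy$ contains $\mathcal{LE}$ and is closed under composition and compositional inversion, then \eqref{mea} converges in $L^2$ for every system.
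\item Both conclusions of Conjecture \ref{conj2} fail for $f_1=t$, $f_2=2t$, $f_3=2(t^3+\sqrt2\,t^2+\log t)$, although these functions satisfy its hypothesis.
\end{enumerate}
\end{Maintheorem}

The assumption on $\Hardy$ in (i) is inherited from the seminorm estimates of \cite{Tsi23}. Unlike Theorem \ref{C}, part (i) gives only a sufficient condition.

\section{Preliminaries}

\subsection{Preliminaries on Hardy fields}

Every element of a Hardy field is eventually monotone. We may enlarge $\Hardy$ so that it contains $\R[t]$ and the logarithms of its positive elements \cite{Bos81}, and we do so throughout. Let $\Hpol$ be the algebra of elements of polynomial growth, and $\B$ the algebra of bounded, hence convergent, elements.

By L'H\^opital's rule, $\lim f/g=\lim f'/g'$ for $f,g\in\Hardy$ whenever $|g|\to\infty$, or $f,g\to0$ and $g\ne0$. Comparing with powers of $t$ and with $\log t$, we get
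\begin{equation}\label{der}
f\ll t^d\quad\Longrightarrow\quad f^{(j)}\ll t^{d-j}\qquad(d\in\Z,\ j\in\N).
\end{equation}
For a weight $W$ we get $W''/W'\to0$. Hence
\begin{equation}\label{reg}
W(t+\theta)/W(t)\to1\quad\text{and}\quad W'(t+\theta)/W'(t)\to1,\quad\text{uniformly for bounded }\theta.
\end{equation}
It follows that, for a fixed large $t_0$,
\begin{equation}\label{int}
\E^W\phi(n)=\lim_{T\to\infty}\frac1{W(T)}\int_{t_0}^T\phi(\fl t)W'(t)\,dt,
\end{equation}
and that the $W$-average of a periodic sequence is its mean.

For a finite-dimensional subspace of $\Hardy$ we always fix functions representing a basis, and use them to represent all its elements. Two such choices agree on a half-line.

\begin{Lemma}\label{zeros}
Let $\mathcal V\subset\Hardy$ be a real subspace of finite dimension $d$. There is $t_0$ such that every non-zero $f\in\mathcal V$ has fewer than $d$ zeros in $[t_0,\infty)$.
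\end{Lemma}

\begin{proof}
Fix a non-zero $g\in\mathcal V$. It has no zeros on some half-line, which settles the multiples of $g$. The space $\{(f/g)':f\in\mathcal V\}\subset\Hardy$ has dimension $d-1$. The claim follows by induction and Rolle's theorem.
\end{proof}

The next lemma is a classical fact from summability theory.

\begin{Lemma}\label{compare}
Let $V\ll W$ be weights and let $\phi$ be bounded. If $\E^W\phi(n)$ exists, then $\E^V\phi(n)$ exists and has the same value.
\end{Lemma}

\begin{proof}
We may assume that $\Phi(T)=\int_{t_0}^T\phi(\fl t)W'(t)\,dt=o(W(T))$. The positive function $\kappa=V'/W'$ has a finite limit. If this limit is non-zero the claim is clear. Otherwise $\kappa$ decreases, and for every $\varepsilon>0$,
\begin{align*}
\Big|\int_{t_0}^T\phi(\fl t)V'(t)\,dt\Big|&=\Big|\kappa(T)\Phi(T)-\int_{t_0}^T\kappa'\Phi\Big|\\
&\le\varepsilon\Big(\kappa(T)W(T)-\int_{t_0}^T\kappa'W\Big)+O_\varepsilon(1)=\varepsilon V(T)+O_\varepsilon(1).\qedhere
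\end{align*}
\end{proof}

Weighted forms of Theorem \ref{bosh} are known; see \cite{BKS25,Rei26}. We derive the form that we need.

\begin{Lemma}\label{torus}
Let $W\ll t$ be a weight and let $f,u\in\Hpol$.
\begin{enumerate}
\item If $f-p\succ\log W$ for all $p\in\Q[t]$, then $\E^We(f(n))=0$.
\item If $1\prec u\ll\log W$, then $\E^We(u(n))$ does not exist.
\end{enumerate}
\end{Lemma}

\begin{proof}
If $f-p\succ\log t$ for all $p\in\Q[t]$, then (i) follows from Theorem \ref{bosh} and Lemma \ref{compare}. So in both parts we are left with a sequence $e(p(n)+u(n))$, where $p\in\Q[t]$ and $1\prec u\ll\log t$. The sequence $e(p(n))$ is periodic and $u'\to0$. By \eqref{reg}, the expression in \eqref{int} equals, up to $o(1)$, the mean of $e(p(n))$ times
\[
I(T)=\frac1{W(T)}\int_{t_0}^Te(u)W'.
\]
Put $\kappa=u'W/W'$. Then $\lim\kappa=\lim u/\log W$ and $(We(u))'=(1+2\pi i\kappa)e(u)W'$. In case (ii) the limit $\kappa_\infty$ is finite, so $I(T)=e(u(T))/(1+2\pi i\kappa_\infty)+o(1)$, which diverges. In case (i) the function $1/(1+2\pi i\kappa)$ tends to $0$ and has finite total variation, and integration by parts gives $I(T)\to0$.
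\end{proof}

\subsection{Preliminaries on nilpotent Lie groups}\label{nil}

Let $G$ be connected and simply connected, with Lie algebra $\g$ and lattice $\Gamma$. The following facts can be found in \cite[Chapter II]{Rag72} and \cite[Chapter 5]{CG90}. The rational span $\g_\Q$ of $\log\Gamma$ is a rational form of $\g$, the set $\log\Gamma$ contains an additive lattice of $\g$, and $\Gamma$ is Zariski dense. A subalgebra is \emph{rational} if it is spanned by elements of $\g_\Q$. By a \emph{rational subgroup} we mean a connected subgroup $H$ with rational Lie algebra. For such $H$ the group $H\cap\Gamma$ is a lattice in $H$, and the orbit $H\Gamma$ is closed. There are countably many rational subgroups, and the center $Z(G)$ is one of them.

A \emph{horizontal character} is a continuous homomorphism $\eta\colon G\to\R$ with $\eta(\Gamma)\subset\Z$. We write $\eta$ also for its differential. Its kernel is a rational subgroup, and the functions $e(\eta)$ are the characters of the maximal factor torus. Horizontal characters of a rational subgroup $H$ are taken with respect to $H\cap\Gamma$.

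The only equidistribution theorem on nilmanifolds needed for Theorems \ref{A}, \ref{B} and \ref{C} is the following classical one.

\begin{Theorem}[Green; see \cite{AGH63}]\label{green}
Let $U\in\g$, and let $H$ be the smallest rational subgroup containing $\exp(\R U)$. Then $\frac1T\int_0^TF(\exp(tU)\Gamma)\,dt\to\int F\,d\mu_{H\Gamma}$ for all $F\in C(G/\Gamma)$.
\end{Theorem}

For a real subalgebra $\mathcal A\subset\Hardy$, let $G(\mathcal A)$ be the set of curves $t\mapsto\exp\xi(t)$ such that $\xi$ has coordinates in $\mathcal A$. By the Baker--Campbell--Hausdorff formula this is a group. So is the set of \emph{rational polynomial curves} $\gamma=\exp\xi$ with $\xi\in\g_\Q[t]$. For such a curve, $\gamma(n)\Gamma$ is periodic. Indeed, $\gamma(n)^{-1}\gamma(n+q)=\exp(qR(n,q))$ for a polynomial $R$ with coefficients in $\g_\Q$, and this lies in $\Gamma$ when $q$ is sufficiently divisible.

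Now let $G$ be possibly disconnected.

\begin{Lemma}\label{orbits}
Let $H$ be a closed connected subgroup of $G$, and let $Z\subset X$ be a finite union of closed $H$-orbits.
\begin{enumerate}
\item If $Z$ contains an orbit of a closed connected subgroup $H'$, then $H'\subset H$.
\item If $X$ is connected and $\vartheta(Z)$ is the whole maximal factor torus, then $H=G^\circ$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(i) The $H'$-orbit is connected, so it lies in one closed $H$-orbit, which is an embedded submanifold. As stabilizers are discrete, comparing tangent spaces gives $\mathfrak h'\subset\mathfrak h$.

(ii) The torus has tangent space $\g/[\g,\g]$. If $\mathfrak h+[\g,\g]\neq\g$, then $\vartheta(Z)$ is a null set. So $\mathfrak h+[\g,\g]=\g$, and in a nilpotent Lie algebra this forces $\mathfrak h=\g$.
\end{proof}

The following reduction to connected groups is standard (cf.\ \cite{Lei05a}).

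\begin{Lemma}\label{embed}
Let $G/\Gamma$ be a nilmanifold, with $G^\circ$ not necessarily simply connected, and let $G'$ be the universal cover of $G^\circ$. Let $b_1,\ldots,b_l\in G$, and let $X'$ be the orbit of the base point under the group generated by $G^\circ$ and the $b_j$. There are a connected, simply connected nilpotent Lie group $\wt G\supset G'$, a lattice $\wt\Gamma$, elements $\wt b_j\in\wt G$, and an embedding $X'\to\wt G/\wt\Gamma$ that preserves base points, commutes with $G'$, and turns the action of $b_j$ into that of $\wt b_j$. The elements $b_j$ and $\wt b_j$ induce the same automorphism of $G'$. If the $b_j$ commute, the $\wt b_j$ can be chosen to commute.
\end{Lemma}

\begin{proof}
Let $\Phi$ be the free nilpotent group of the same step as $G$ on generators $\wt b_1,\ldots,\wt b_l$, or the free abelian group if the $b_j$ commute. It acts on $G'$ through $\wt b_j\mapsto\Ad(b_j)$, and this action is unipotent because $G$ is nilpotent. It therefore extends to a unipotent action of the Mal'cev completion $\Phi_\R$ \cite[Chapter II]{Rag72}, and $\wt G=G'\rtimes\Phi_\R$ is nilpotent. The natural homomorphism $G'\rtimes\Phi\to G$ is a local diffeomorphism. So the preimage $\wt\Gamma$ of $\Gamma$ is discrete, and $(G'\rtimes\Phi)/\wt\Gamma\cong X'$. This space is a union of components of $X$, hence compact. Since $\Phi_\R/\Phi$ is compact too, $\wt\Gamma$ is a lattice in $\wt G$.
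\end{proof}

Applied to those $a_i$ that lie outside $G^\circ$, the lemma turns $v(n)\Gamma$ into $g(n)\wt\Gamma$ with $g\in\wt G(\Hpol)$. By Lemma \ref{orbits}(i), a closed connected subgroup of $\wt G$ that has an orbit inside $X'$ lies in $G^\circ$. For this reason it suffices to prove Theorems \ref{B}, \ref{C} and \ref{E} for connected $G$.

\subsection{Preliminaries on groups of polynomial maps}\label{poly}

Let $G$ be connected and simply connected, and let $\g=\g_1\supset\g_2\supset\cdots$ be the lower central series. Given $j,D\in\N$, put
\[
\mathfrak p=\sum_{i\ge1}\g_i\otimes\{R\in\R[z_1,\ldots,z_j]:\deg R\le iD\}.
\]
Under the pointwise bracket this is a finite-dimensional nilpotent Lie algebra. It is invariant under translations and contains all polynomials $\R^j\to\g$ of degree at most $D$. Let $\Poly=\exp\mathfrak p$, a group of maps $\R^j\to G$, and let $\Lambda=\{P\in\Poly:P(\Z^j)\subset\Gamma\}$. The group $\Lambda$ is discrete, because an element of $\mathfrak p$ is determined by its values on a fixed finite subset of $\Z^j$. Also $\log\Lambda$ spans $\mathfrak p$, so $\Lambda$ is a lattice \cite[Theorem 2.1]{Rag72}. Define
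\[
\wh G=\Poly\rtimes\R^j,\qquad\wh\Gamma=\Lambda\rtimes\Z^j,\qquad\wh X=\wh G/\wh\Gamma,
\]
where $z\in\R^j$ is written as $S^z$ and $S^zPS^{-z}=P(\cdot+z)$. Translations act unipotently on $\mathfrak p$, so $\wh X$ is a nilmanifold. It contains the closed subset $\wh X_0=\Poly\wh\Gamma\cong\Poly/\Lambda$, and on this subset we have the continuous map
\[
\ev\colon\wh X_0\to X,\qquad\ev(P\wh\Gamma)=P(0)\Gamma .
\]

\subsection{Preliminaries on local limits}

Let $x_N\colon[0,1]\to X$ be measurable maps. A measurable family $(\mu_s)_{s\in[0,1]}$ of probability measures on $X$ is a \emph{local limit} of $(x_N)$ if, along some subsequence,
\begin{equation}\label{young}
\int_0^1\psi(s)\,\Phi(s,x_N(s))\,ds\longrightarrow\int_0^1\psi(s)\int_X\Phi(s,x)\,d\mu_s(x)\,ds
\end{equation}
for all $\psi\in L^1[0,1]$ and $\Phi\in C([0,1]\times X)$. Such families are also known as Young measures. Every subsequence has a local limit: take a weak$^*$ limit of the images of Lebesgue measure under $s\mapsto(s,x_N(s))$, disintegrate it over $s$, and approximate $\psi$ by continuous functions.

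Fix a weight $W$. A \emph{sequence of windows} is a sequence of intervals $[\alpha_N,\beta_N]$ with $\alpha_N\to\infty$ and $\beta_N-\alpha_N\to\infty$. We parametrize them by the maps $\tau_N\colon[0,1]\to[\alpha_N,\beta_N]$ given by
\[
W(\tau_N(s))=W(\alpha_N)+s\Delta_N,\qquad\Delta_N=W(\beta_N)-W(\alpha_N).
\]
The local limits of a sequence $(x_n)$ along these windows are those of the maps $s\mapsto x_{\fl{\tau_N(s)}}$. The \emph{standard windows} are given by $\beta_N=N$ and $W(\alpha_N)=\sqrt{W(N)}$. Their lengths tend to infinity by \eqref{reg}.

\begin{Lemma}\label{local}
Let $(x_n)$ be a sequence in $X$ and $\mu$ a probability measure on $X$.
\begin{enumerate}
\item We have $\E^WF(x_n)=\int F\,d\mu$ for all $F\in C(X)$ if and only if every local limit along the standard windows satisfies $\mu_s=\mu$ for almost every $s$.
\item The sequence is well distributed in $X$ if and only if, for $W=t$, every local limit along every sequence of windows satisfies $\mu_s=\mu_X$ for almost every $s$.
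\end{enumerate}
\end{Lemma}

\begin{proof}
Let $A(T)$ be the expression under the limit in \eqref{int}, for $\phi(n)=F(x_n)$. For the standard windows and $0<b\le1$, a change of variables gives $\int_0^bF(x_{\fl{\tau_N(s)}})\,ds=bA(\tau_N(b))+o(1)$. One direction of (i) follows by letting $b$ vary, and the other by taking $b=1$. Part (ii) is proved in the same way. Here the condition $\alpha_N\to\infty$ is harmless, since we may remove a negligible initial part of each interval.
\end{proof}

\section{Reducing Theorems \ref{A} and \ref{B} to Theorem \ref{E}}

Call a measure on $X$ \emph{algebraic with group $H$} if it equals $\frac1q\sum_{r=0}^{q-1}\mu_{Hy_r}$, where $H$ is a closed connected subgroup and the orbits $Hy_r$ are closed. Everything rests on the following result, which is proved in Section \ref{proofE}.

\begin{Maintheorem}\label{E}
Let $v$ be a Hardy sequence in $G$ and $W$ a weight. If $(\mu_s)$ is a local limit of $(v(n)\Gamma)$ along any sequence of windows, then $\mu_s$ is algebraic for almost every $s$.
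\end{Maintheorem}

The group and the orbits may depend on $s$ and on the subsequence. We will also apply the theorem to $(v(n)\Gamma,\,n\bmod m)\in X\times\Z/m\Z$, which is the orbit of a Hardy sequence in $G\times\Z$.

\begin{proof}[Proof of Theorem \ref{A}, except for density]
Clearly (iii) implies (i), and (i) implies (ii). Assume (ii), fix $m\in\N$, and let $(\mu_s)$ be a local limit of $(v(n)\Gamma,\,n\bmod m)$ along the standard windows. For almost every $s$, the measure $\mu_s$ is algebraic with some group $H\subset G^\circ$. By Lemma \ref{local}, it also projects to Haar measure on the maximal factor torus and to the uniform measure on $\Z/m\Z$. Lemma \ref{orbits}(ii), applied to the projection of its support to $X$, gives $H=G^\circ$. Hence $\mu_s$ is the product of $\mu_X$ and the uniform measure. Now Lemma \ref{local} gives (iii).

The same argument, with $m=1$, $W=t$ and arbitrary windows, proves the statement on well distribution.
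\end{proof}

For connected $G$, a \emph{factorization} of a curve $g\in G(\Hpol)$ is an identity
\begin{equation}\label{fact}
g=\sigma h\gamma,
\end{equation}
where $\sigma\in G(\B)$, $h\in L(\Hpol)$ for a rational subgroup $L$, and $\gamma$ is a rational polynomial curve. Let $q$ be a period of $\gamma(n)\Gamma$, and put
\begin{gather*}
\sigma_\infty=\lim_{t\to\infty}\sigma(t),\qquad H=\sigma_\infty L\sigma_\infty^{-1},\qquad Y_r=\sigma_\infty L\gamma(r)\Gamma,\\
\mathcal U=\{\eta\circ h-p:\ \eta\text{ a non-trivial horizontal character of }L,\ p\in\Q[t]\}.
\end{gather*}
The group $\Gamma_r=L\cap\gamma(r)\Gamma\gamma(r)^{-1}$ is commensurable with $L\cap\Gamma$. So $L\gamma(r)\Gamma\cong L/\Gamma_r$ is compact, and $Y_r$ is a closed $H$-orbit. For $n\equiv r\pmod q$ we have
\begin{equation}\label{class}
g(n)\Gamma=\sigma(n)h(n)\gamma(r)\Gamma .
\end{equation}

\begin{Lemma}\label{suff}
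Let $W\ll t$ be a weight with $\log W\prec u$ for all $u\in\mathcal U$. Then $(g(n)\Gamma)$ is $W$-uniformly distributed in $Y_r$ along every progression contained in $q\N+r$.
\end{Lemma}

\begin{proof}
The horizontal characters of $L$ with respect to $\Gamma_r$ are rational multiples of those with respect to $L\cap\Gamma$. By Lemma \ref{torus}(i) and Weyl's criterion, the projection of $h(n)\Gamma_r$ to the maximal factor torus of $L/\Gamma_r$ is $W$-uniformly distributed. In Mal'cev coordinates, $h(n)$ has the form \eqref{v}. So Theorem \ref{A} shows that $h(n)\Gamma_r$ is $W$-uniformly distributed along every progression. Now use \eqref{class}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
We may assume that $G$ is connected and $v(n)=g(n)$ with $g\in G(\Hpol)$. Choose a factorization \eqref{fact} with $\dim L$ minimal.

Every $u=\eta\circ h-p\in\mathcal U$ is unbounded. To see this, choose $U\in\mathfrak l\cap\g_\Q$ with $\eta(U)=1$ and write $h=\exp(uU)\,h_1\exp(pU)$. Then $h_1$ takes values in $\ker\eta$, so a bounded $u$ would contradict minimality.

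The elements $u\in\mathcal U$ with $u\ll t$ lie in a finite-dimensional space. Functions of different growth are linearly independent, so these elements have only finitely many growth rates. Let $\lambda$ be the absolute value of a slowest growing element of $\mathcal U\cup\{t\}$. Then $1\prec\lambda\ll t$, so $\lambda$ is a weight.

By Lemma \ref{suff}, condition (ii) holds whenever $W\ll t$ and $\log W\prec\lambda$. In particular it holds for $W=\lambda$, so every point of $Y_r$ is an accumulation point of $(g(qn+r)\Gamma)$. By \eqref{class} there are no others. Since (ii) clearly implies (i), two claims remain.

\medskip\noindent\textbf{Claim 1.} \emph{If $W\ll t$ and (ii) holds, then $\log W\prec\lambda$.}

Otherwise some $u=\eta\circ h-p\in\mathcal U$ satisfies $u\ll\log W$. After multiplying by a positive integer, we may assume that $p\in\Z[t]$ and $\eta(\Gamma_r)\subset\Z$ for all $r$. By (ii) and \eqref{class}, the sequence $e(u(n))=e(\eta(h(n)))$ has $W$-average zero along each residue class mod $q$. This contradicts Lemma \ref{torus}(ii).

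\medskip\noindent\textbf{Claim 2.} \emph{For every weight $W$, (i) implies (ii).}

Let $\mu$ be the limit measure given by (i). The weight $V=\min(W,\lambda)$ satisfies $V\ll t$ and $\log V\prec\lambda$, so (ii) holds for $V$. By Lemma \ref{compare}, $\mu=\frac1q\sum_r\mu_{Y_r}$.

Let $m$ be a multiple of $q$, and let $(\nu_s)$ be a local limit of $(g(n)\Gamma,\,n\bmod m)$ along the standard windows of $W$. For almost every $s$, the measure $\nu_s$ is algebraic with some group $H'$, and it projects to $\mu$. So $\bigcup_rY_r$ is a finite union of closed $H'$-orbits, and Lemma \ref{orbits}(i) gives $H\subset H'$. Thus $\nu_s$ is $H$-invariant. By \eqref{class}, it gives mass $1/m$ to each of the $H$-orbits $Y_{j\bmod q}\times\{j\}$. This determines $\nu_s$, and Lemma \ref{local} gives (ii).
\end{proof}

\begin{proof}[Proof of the density statement in Theorem \ref{A}]
We may assume that $X$ is not a point. If $(\vartheta(v(n)\Gamma))$ is dense, then every point of the torus is an accumulation point of it. So $\vartheta(\bigcup_rY_r)$ is the whole torus, and Lemma \ref{orbits}(ii) gives $Y_r=X$. The converse is clear.
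\end{proof}

\section{Proof of Theorem \ref{E}}\label{proofE}

In this section $G$ is connected and simply connected, and a weight $W$ and a sequence of windows are fixed. We first give a criterion for a measure to be Haar measure. We then prove an analogue of Theorem \ref{E} in continuous time. Finally we pass to integer times by replacing a curve with the curve of its Taylor polynomials.

\subsection{A criterion for Haar measure}

\begin{Lemma}\label{rigid}
Let $\mu$ be a probability measure on $X$ that is invariant under $\exp(\R U)$ for some non-zero $U\in\g$. Suppose that $\mu$ projects to Haar measure on $M\backslash X$ for every non-trivial normal rational subgroup $M$. Then $\mu=\mu_X$.
\end{Lemma}

\begin{proof}
Let $\mathfrak m$ be the smallest rational subalgebra containing $\Ad(G)U$. The group $\Ad(\Gamma)$ preserves both $\g_\Q$ and $\Ad(G)U$, so it preserves $\mathfrak m$. By Zariski density $\mathfrak m$ is an ideal. Thus $M=\exp\mathfrak m$ is a non-trivial normal rational subgroup.

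Let $\Omega$ be the set of $g\in G$ for which $\Ad(g^{-1})U$ lies in a proper rational subalgebra of $\mathfrak m$. By the minimality of $\mathfrak m$, this is a countable union of proper algebraic subsets of $G$, so it is a null set. It is invariant under $Z(G)$ and under right multiplication by $\Gamma$. Hence its image in $X$ is the preimage of a null subset of $Z(G)\backslash X$, and so has $\mu$-measure zero.

For $F\in C(X)$ put $F_M(x)=\int F\,d\mu_{Mx}$. This is a continuous function on $M\backslash X$. If $g\notin\Omega$, then Theorem \ref{green}, applied to $\exp(tU)g\Gamma=g\exp(t\Ad(g^{-1})U)\Gamma$, gives
\[
\frac1T\int_0^TF(\exp(tU)g\Gamma)\,dt\longrightarrow F_M(g\Gamma).
\]
Integrating against $\mu$ and using invariance, we get $\int F\,d\mu=\int F_M\,d\mu$. The same holds for $\mu_X$. Finally $\int F_M\,d\mu=\int F_M\,d\mu_X$ by hypothesis.
\end{proof}

\subsection{The continuous case}

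Call a sequence $(\phi_N)$ of real functions on $[0,1]$ \emph{tame} if $\phi_N=u_N\circ\tau_N$ for all large $N$, where the $u_N$ lie in one finite-dimensional subspace of $\Hardy$. No bound on the $u_N$ is assumed, and $N$ may run through a subsequence. Tame sequences form an algebra that contains every sequence of constants. This algebra is closed under differentiation, because
\[
\phi_N'=(\Delta_Nu_N'/W')\circ\tau_N .
\]
By Lemma \ref{zeros}, for each tame sequence there is a bound $B$ such that, for large $N$,
\begin{equation}\label{tame}
\phi_N\text{ vanishes identically or has at most $B$ zeros.}
\end{equation}
A sequence of curves $g_N\colon[0,1]\to G$ is \emph{tame} if the coordinates of $\log g_N$ are tame. Such sequences form a group.

\begin{Proposition}\label{crit}
Let $(g_N)$ be tame and let $E\subset[0,1]$ be measurable. Suppose that $|(\eta\circ g_N)'|\to\infty$ in measure on $E$ for every non-trivial horizontal character $\eta$. Then every local limit $(\mu_s)$ of $x_N=g_N\Gamma$ satisfies $\mu_s=\mu_X$ for almost every $s\in E$.
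\end{Proposition}

\begin{proof}
We use induction on $\dim G$, the case of the trivial group being clear. Pass to a subsequence along which \eqref{young} holds. The hypothesis passes to $G/M$ for each of the countably many non-trivial normal rational subgroups $M$. So for almost every $s\in E$, the measure $\mu_s$ projects to Haar measure on all the quotients $M\backslash X$. By Lemma \ref{rigid}, it remains to show that $\mu_s$ is invariant under a non-trivial one-parameter subgroup.

Write $g_N=\exp\xi_N$. The velocity
\[
A_N=g_N'g_N^{-1}=\sum_{i\ge0}\frac{(\operatorname{ad}\xi_N)^i}{(i+1)!}\,\xi_N'
\]
has tame coordinates. Since $\eta(A_N)=(\eta\circ g_N)'$, we have $|A_N|\to\infty$ in measure on $E$, for any Euclidean norm on $\g$. Put
\[
\kappa_N=(1+|A_N|^2)^{-1/2},\qquad U_N=\kappa_NA_N .
\]
The derivative of $\kappa_N$, and that of each coordinate of $U_N$, is $\kappa_N^3$ times a tame sequence. By \eqref{tame}, we can divide $[0,1]$ into boundedly many intervals on which all these bounded functions are monotone. Pass to a subsequence along which the division points converge, and let $\Sigma$ be the finite set of their limits. By Helly's selection theorem we may also assume that $\kappa_N\to\kappa$ and $U_N\to U$ pointwise. Then $|U|^2=1-\kappa^2$, and $\kappa=0$ almost everywhere on $E$.

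On each component of $[0,1]\setminus\Sigma$ the function $\kappa$ is monotone, so its zero set there is an interval $I$. Let $a<b$ be points of $I$. For large $N$ the function $\kappa_N$ is monotone on $[a,b]$. For smooth $F$ and $A\in\g$, write $AF(x)=\frac d{dt}\big|_{t=0}F(\exp(tA)x)$. Then $(F\circ x_N)'(s)=(A_N(s)F)(x_N(s))$, and integration by parts gives
\[
\Big|\int_a^b(U_N(s)F)(x_N(s))\,ds\Big|=\Big|\int_a^b\kappa_N\,(F\circ x_N)'\,ds\Big|\le2\|F\|_\infty\big(\kappa_N(a)+\kappa_N(b)\big)\to0 .
\]
Since $U_N\to U$ in $L^1$, it follows from \eqref{young} that $\int_a^b\int U(s)F\,d\mu_s\,ds=0$. Now let $a,b$ vary, and let $F$ run through a countable $C^1$-dense set. We find that for almost every $s$ with $\kappa(s)=0$, we have $\int U(s)F\,d\mu_s=0$ for all smooth $F$. This says that $\mu_s$ is invariant under $\exp(\R U(s))$, and for these $s$ we have $|U(s)|=1$.
\end{proof}

\begin{Proposition}\label{cont}
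Let $(g_N)$ be tame and let $(\mu_s)$ be a local limit of $(g_N\Gamma)$. Then for almost every $s$, the measure $\mu_s$ is a translate of $\mu_{H\Gamma}$ for some rational subgroup $H$.
\end{Proposition}

\begin{proof}
These translates form a $\sigma$-compact set of measures. So the set $E$ of those $s$ for which the conclusion fails is measurable. Suppose that its Lebesgue measure $|E|$ is positive, and pass to a subsequence along which \eqref{young} holds.

Consider all choices of a further subsequence, a compact interval $J$ with $|J\cap E|>0$, a rational subgroup $H$, and identities
\[
g_N(s)=\sigma_N(s)\,h_N(s)\,\gamma_N\qquad(0\le s\le1)
\]
with the following properties: $(\sigma_N)$ is tame and converges uniformly on $J$ to a curve $\sigma$, $(h_N)$ is tame with values in $H$, and $\gamma_N\in\Gamma$. One such choice is $H=G$ and $h_N=g_N$. Fix a choice with $\dim H$ minimal.

\medskip\noindent\textbf{Claim.} \emph{If $\eta$ is a non-trivial horizontal character of $H$ and $\phi_N=\eta\circ h_N$, then $|\phi_N'|\to\infty$ in measure on $J\cap E$.}

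We may assume that $\eta(H\cap\Gamma)=\Z$. If the claim fails, there are $C,\delta>0$ such that, for infinitely many $N$, the set $\{s\in J:|\phi_N'(s)|\le C\}$ meets $E$ in measure at least $\delta$. By \eqref{tame}, applied to $(\phi_N')^2-C^2$, this set is a union of boundedly many intervals. So one of them, say $J_N$, satisfies $|J_N\cap E|\ge\delta'$ for a fixed $\delta'>0$. Along a subsequence the endpoints of $J_N$ converge. Hence there is a compact interval $J'$ with $|J'\cap E|>0$ that lies in infinitely many $J_N$.

For these $N$ let $m_N=\fl{\phi_N(\min J')}$. The functions $\phi_N-m_N$ are uniformly bounded and $C$-Lipschitz on $J'$, so along a subsequence they converge uniformly there. Choose $b\in H\cap\Gamma$ with $\eta(b)=1$. Then
\[
g_N=\big(\sigma_Nb^{\phi_N-m_N}\big)\big(b^{m_N-\phi_N}h_Nb^{-m_N}\big)\big(b^{m_N}\gamma_N\big),
\]
and the middle factor takes values in $\ker\eta$. This contradicts the minimality of $\dim H$, and proves the claim.

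\medskip
Pass to a subsequence along which $h_N(H\cap\Gamma)$ has a local limit in $H/(H\cap\Gamma)$. By the claim and Proposition \ref{crit}, this limit is Haar measure for almost every $s\in J\cap E$. We have $g_N\Gamma=\sigma_Nh_N\Gamma$, and $\sigma_N\to\sigma$ uniformly on $J$. So $\mu_s$ is the translate of $\mu_{H\Gamma}$ by $\sigma(s)$ for almost every $s\in J\cap E$. This contradicts the definition of $E$.
\end{proof}

\subsection{The discrete case}

\begin{proof}[Proof of Theorem \ref{E}]
By Section \ref{nil} we may assume that $G$ is connected and $v(n)=g(n)$, where $g=\exp\xi\in G(\Hpol)$. Let $G$ be $c$-step nilpotent, let $|\xi|\ll t^d$ with $d\in\N$, and put $D=d(c+1)$. We use the groups of Section \ref{poly} with $j=1$.

\medskip\noindent\textbf{Step 1: the lifted curve.} Define $P_t\in\Poly$ and $\wh g(t)\in\wh G$ by
\[
P_t(z)=\exp\Big(\sum_{i=0}^D\frac{\xi^{(i)}(t)}{i!}z^i\Big),\qquad\wh g(t)=P_tS^t .
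\]
By \eqref{der} and Taylor's theorem, $\log P_t(z)-\xi(t+z)=O(t^{d-D-1})$ for bounded $z$. The map $(A,B)\mapsto\log(\exp(A)\exp(-B))$ is a polynomial of degree at most $c$ that vanishes for $A=B$. So it is $O(|A-B|(1+|A|+|B|)^c)$. By the choice of $D$,
\begin{equation}\label{taylor}
P_t(z)\,g(t+z)^{-1}\to1_G\quad\text{as }t\to\infty,\text{ uniformly for bounded }z.
\end{equation}

Since $\wh g\in\wh G(\Hardy)$, the curves $\wh g\circ\tau_N$ form a tame sequence. Refine the subsequence that defines $(\mu_s)$ so that $\wh g(\tau_N(s))\wh\Gamma$ has a local limit $(\wh\mu_s)$ along it. By Proposition \ref{cont}, almost every $\wh\mu_s$ is the invariant measure on a closed orbit of a closed connected subgroup of $\wh G$.

\medskip\noindent\textbf{Step 2: $\wh\mu_s$ is invariant under $S^\R$.} Fix $\theta\in\R$. By \eqref{taylor}, the element
\[
\wh g(t+\theta)\big(S^\theta\wh g(t)\big)^{-1}=P_{t+\theta}\,P_t(\cdot+\theta)^{-1}
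\]
tends to the identity pointwise in $z$. As $\mathfrak p$ is finite-dimensional, it tends to the identity in $\Poly$. For $0\le a<b\le1$ and $F\in C(\wh X)$ we have
\[
\int_a^bF\big(\wh g(\tau_N(s))\wh\Gamma\big)\,ds=\int_{\tau_N(a)}^{\tau_N(b)}F\big(\wh g(t)\wh\Gamma\big)\frac{W'(t)}{\Delta_N}\,dt .
\]
The probability density $W'/\Delta_N$ on $[\alpha_N,\beta_N]$ is monotone. Its maximum tends to $0$, by \eqref{reg} and because $\beta_N-\alpha_N\to\infty$. So replacing $\wh g(t)$ by $\wh g(t+\theta)$, and hence by $S^\theta\wh g(t)$, changes the integral by $o(1)$. Using all rational $\theta$, we conclude that $\wh\mu_s$ is $S^\R$-invariant for almost every $s$.

\medskip\noindent\textbf{Step 3: returning to $X$.} Every point of $\wh X$ is uniquely of the form $S^\theta y$ with $\theta\in[0,1)$ and $y\in\wh X_0$. Define $\pi\colon\wh X\to X$ by $\pi(S^\theta y)=\ev(y)$. This map is continuous outside $\wh X_0$, and $\wh X_0$ is a null set for every $S^\R$-invariant probability measure. If $t=n+\theta$ with $n=\fl t$, then $\wh g(t)=S^\theta P_t(\cdot-\theta)S^n$. Therefore
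\[
\pi(\wh g(t)\wh\Gamma)=P_t(-\theta)\Gamma,
\]
and by \eqref{taylor} the distance from this point to $g(\fl t)\Gamma$ tends to $0$. It follows that $\mu_s=\pi_*\wh\mu_s$ for almost every $s$.

\medskip\noindent\textbf{Step 4: $\pi_*\wh\mu_s$ is algebraic.} Fix $s$ for which the conclusions of Steps 1 and 2 hold, and write $\wh\mu_s=\mu_{Ly}$ with $L$ closed and connected. By Lemma \ref{orbits}(i) we have $S^\R\subset L$. So $L=K\rtimes S^\R$, where $K=L\cap\Poly$ is connected, and we may take $y\in\wh X_0$.

The flow $S^\R$ on $\wh X$ is the suspension of the map $S^1$ on $\wh X_0$. Hence
\[
\wh\mu_s=\int_0^1S^\theta_*\nu\,d\theta
\]
for an $S^1$-invariant probability measure $\nu$ on $Ly\cap\wh X_0$, and $\pi_*\wh\mu_s=\ev_*\nu$. Each element of $K$ preserves $\wh\mu_s$ and all the fibers $S^\theta\wh X_0$. It therefore preserves $S^\theta_*\nu$ for almost every $\theta$, and by continuity it preserves $\nu$.

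Let $\chi\colon\wh G\to\R$ be the homomorphism $PS^\theta\mapsto\theta$. The stabilizer of $y$ in $L$ is cocompact in $L$ and lies in a conjugate of $\wh\Gamma$. So its image under $\chi$ is $q\Z$ for some $q\in\N$, and $\chi$ induces a continuous map $Ly\to\R/q\Z$ whose fibers are the $K$-orbits. Thus $Ly\cap\wh X_0$ consists of the $q$ closed orbits $KS^ry$, $0\le r<q$, and $S^1$ permutes them cyclically. It follows that $\nu=\frac1q\sum_r\mu_{KS^ry}$.

Finally, $H=\{P(0):P\in K\}$ is a connected Lie subgroup of $G$, hence closed. We have $\ev(Px)=P(0)\ev(x)$ for $P\in\Poly$ and $x\in\wh X_0$. Therefore $\ev_*\nu=\frac1q\sum_r\mu_{Hy_r}$ with $y_r=\ev(S^ry)$.
\end{proof}

\section{Proof of Theorem \ref{C}}

From now on $\ff=(f_1,\ldots,f_k)$, and for commuting $a_1,\ldots,a_k$ we write $a^y=a_1^{y_1}\cdots a_k^{y_k}$. By Theorem \ref{B}, condition (ii) of Theorem \ref{C} amounts to the existence of the averages. Since $\Gamma$ may be replaced by a conjugate, the base point in that condition is arbitrary.

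\begin{proof}[Proof that (i) implies (ii)]
By Lemma \ref{embed} we may assume that $G$ is connected. Let $\mathcal R$ be the real span of $\M\cap\Q[t]$. It is an algebra with $\R\subset\mathcal R\subset\M\cap\R[t]$. Consider the factorizations \eqref{fact} of $g=a^{\ff}$ in which
\begin{equation}\label{special}
h=\exp(\zeta)\,P,\qquad\zeta\in\mathfrak a\otimes\M,\qquad P\in L(\mathcal R),
\end{equation}
for some abelian subalgebra $\mathfrak a\subset\mathfrak l$. The elements $\log a_i$ commute, so $h=g$ is of this form. Choose such a factorization with $\dim L$ minimal.

Let $\eta$ be a non-trivial horizontal character of $L$, let $p\in\Q[t]$, and put $u=\eta\circ h-p$. We have $\eta\circ h=\eta(\zeta)+\eta\circ P\in\M$. By Property (Q$_W$) and Lemma \ref{suff}, it suffices to show that $u$ is unbounded.

Suppose that $u$ is bounded. Then $p\in\M\cap\Q[t]\subset\mathcal R$. Choose $U\in\mathfrak l\cap\g_\Q$ with $\eta(U)=1$. If $\eta(\mathfrak a)\ne0$, choose $A\in\mathfrak a$ with $\eta(A)=1$ and put $\rho=p-\eta\circ P\in\mathcal R$. Then $\eta(\zeta)=u+\rho$, and
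\[
h=\exp(uA)\cdot\exp\big(\zeta-\eta(\zeta)A\big)\cdot\big[\exp(\rho A)\,P\exp(-pU)\big]\cdot\exp(pU).
\]
If $\eta(\mathfrak a)=0$, then $u$ is a bounded polynomial, hence constant. With $b=\exp(uU)$ we get
\[
h=b\cdot\exp\big(\Ad(b^{-1})\zeta\big)\cdot\big[b^{-1}P\exp(-pU)\big]\cdot\exp(pU).
\]
In both cases the first factor is bounded, the last is a rational polynomial curve, and the middle two have the form \eqref{special} in the group $\ker\eta$. This contradicts minimality.
\end{proof}

\begin{proof}[Proof that (ii) implies (i)]
Call $r_1,\ldots,r_m\in\Z[t]$ a \emph{chain} if for each $j$ there are a real linear form $\ell_j$ and a real polynomial $R_j$ with
\begin{equation}\label{chain}
r_j=\ell_j(\ff)+R_j(r_1,\ldots,r_{j-1})+o(1).
\end{equation}
Let $\M'$ consist of those $f\in\Hardy$ that can be written as $\ell(\ff)+R(r_1,\ldots,r_m)+o(1)$ for some chain, linear form $\ell$ and real polynomial $R$. Chains can be concatenated, so $\M'$ is a vector space. It contains the $f_i$ and $\B$. A non-zero multiple of any $p\in\M'\cap\Q[t]$ can be appended to a chain that represents $p$, so $\M'\cap\Q[t]$ is closed under multiplication. Hence $\M\subset\M'$.

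Suppose that Property (Q$_W$) fails. After scaling, there are $f\in\M$ and $p\in\Z[t]$ with $1\prec f-p\ll\log W$. By Lemma \ref{torus}(ii), $\E^We(f(n))$ does not exist. Fix a chain $r_1,\ldots,r_m$ that represents $f$. For $0\le j\le m$, let $\mathcal N_j$ be the class of sequences
\begin{equation}\label{Nj}
F\big(a^{\ff(n)}P(r_1(n),\ldots,r_j(n))\Gamma\big)+o(1),
\end{equation}
where $G/\Gamma$ is a nilmanifold with $G$ connected, the $a_i\in G$ commute, $F$ is continuous, and $\log P\colon\R^j\to\g$ is a polynomial. Taking $G=\R$ shows that $e(f(n))\in\mathcal N_m$. We claim that $\mathcal N_j\subset\mathcal N_{j-1}$. This gives $e(f(n))\in\mathcal N_0$, which contradicts (ii).

Given \eqref{Nj}, form $\wh G=\Poly\rtimes\R^j$ as in Section \ref{poly}, with $D$ so large that $P\in\Poly$. Regard $a^y$ as a constant map in $\Poly$, so that it commutes with every $S^z$. Extend $F\circ\ev$ to a continuous function $\wh F$ on $\wh X$. For $z\in\Z^j$,
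\[
\wh F(a^yS^zP\wh\Gamma)=\wh F\big(a^yP(\cdot+z)\wh\Gamma\big)=F(a^yP(z)\Gamma).
\]
Define a homomorphism $\R^k\to\wh G$ and a polynomial map $\R^{j-1}\to\wh G$ by
\[
\wh a^{\,y}=a^yS^{(0,\ldots,0,\ell_j(y))},\qquad\wh P(z)=S^{(z,R_j(z))}P.
\]
By \eqref{chain}, the sequence \eqref{Nj} equals $\wh F\big(\wh a^{\,\ff(n)}\wh P(r_1(n),\ldots,r_{j-1}(n))\wh\Gamma\big)+o(1)$. So it lies in $\mathcal N_{j-1}$.
\end{proof}

\section{Corollary \ref{cor} and Theorem \ref{D}}

We pass to integer parts by the suspension argument of \cite{Fra09}. Let $a_1,\ldots,a_k\in G$ commute and let $x\in X$. After conjugating $\Gamma$ and applying Lemma \ref{embed} to $a_1,\ldots,a_k$, we may assume that $x$ is the base point and that $G$ is connected and simply connected. Put
\[
\Gamma^*=\Gamma\times\Z^k,\qquad b^y=(a^y,y)\in G\times\R^k,\qquad\Psi(x,y)=a^{-\{y\}}x\quad\text{for }(x,y)\in X\times\T^k,
\]
where integer and fractional parts are taken in each coordinate. Then $\Psi(b^y\Gamma^*)=a^{\fl y}\Gamma$, and $\Psi\circ b^m=a^m\circ\Psi$ for $m\in\Z^k$. The map $\Psi$ is continuous wherever all $y_i\neq0$.

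\begin{proof}[Proof of Corollary \ref{cor}]
Let $L$ be the smallest rational subgroup containing all $a^y$, $y\in\R^k$. If $\eta$ is a non-trivial horizontal character of $L$, then the linear form $y\mapsto\eta(a^y)$ is non-zero, by minimality. So $\eta(a^{\ff})$ is a non-trivial linear combination of the $f_i$. By scaling, the hypothesis holds for all $p\in\Q[t]$. Theorem \ref{bosh} and Theorem \ref{A} now show that $(a^{\ff(n)}\Gamma)$ is uniformly distributed in $L\Gamma$. In particular $L\Gamma=\overline{a_1^\R\cdots a_k^\R\Gamma}$. This proves the second assertion.

Apply this to $b$. The sequence $(b^{\ff(n)}\Gamma^*)$ has a limiting distribution $\nu$ that is invariant under all $b^y$, and so projects to Lebesgue measure on $\T^k$. Thus $\Psi$ is continuous $\nu$-almost everywhere, and $(a^{\fl{\ff(n)}}\Gamma)$ has limiting distribution $\Psi_*\nu$. This measure is invariant under $a_1,\ldots,a_k$ and is supported on $\overline{a_1^\Z\cdots a_k^\Z\Gamma}$. A $\Z^k$-action by translations on a nilmanifold is uniquely ergodic on each orbit closure \cite{Lei05b}, so $\Psi_*\nu$ is the Haar measure of that set.
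\end{proof}

\begin{proof}[Proof of Theorem \ref{D}(i)]
We first show that the averages of $F(a^{\fl{\ff(n)}}x)$ converge for all commuting $a_i$ and continuous $F$. Applied to a product of nilmanifolds, this gives the pointwise statement.

By Theorem \ref{C}, the sequence $z_n=b^{\ff(n)}\Gamma^*$ has a limiting distribution along each residue class mod $m$, for every sufficiently divisible $m$. Let $I$ be the set of those $i$ for which $f_i-p_i$ is bounded for some $p_i\in\Q[t]$. For $i\in I$ the function $f_i-p_i$ converges monotonically. So $\{f_i(n)\}$ converges in $[0,1]$ along each residue class, again if $m$ is sufficiently divisible. For $i\notin I$, Property (Q) and Theorems \ref{bosh} and \ref{A} show that $f_i(n)$ is uniformly distributed mod $1$ along each residue class.

Fix a class, and define $\Psi'$ like $\Psi$, but with $\{y_i\}$ replaced by the limit of $\{f_i(n)\}$ for $i\in I$. Along this class, $a^{\fl{\ff(n)}}\Gamma$ is within $o(1)$ of $\Psi'(z_n)$. Also $\Psi'$ is continuous almost everywhere for the limiting distribution of $z_n$. So the averages converge.

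For mean convergence we use \cite[Proposition 3.1]{Tsi23}, which gives the following under our assumption on $\Hardy$. Suppose that all $f_i$, and all $f_i-f_j$ with $i\ne j$, are $\succ\log t$. Then there is $d$ such that, for every bounded sequence $(c_n)$,
\[
\frac1N\sum_{n=1}^Nc_n\prod_iT^{\fl{f_i(n)}}F_i\longrightarrow0\quad\text{in }L^2
\]
whenever some $F_i$ is orthogonal to the Host--Kra factor $\mathcal Z_d$.

We may assume that $T$ is ergodic. By Property (Q), each $f_i$ and each $f_i-f_j$ is either bounded or $\succ\log t$. Partition $\N$ into finitely many sets $E$ according to the values of those sequences $\fl{f_i(n)}$ and $\fl{f_i(n)}-\fl{f_j(n)}$ that are bounded. For $n\in E$, the summand in \eqref{mea} is a fixed function times $\prod_{i\in J}T^{\fl{f_i(n)}}\wt F_i$, where the $\wt F_i$ are bounded and $(f_i)_{i\in J}$ satisfies the hypothesis above. Taking $c_n=1_E(n)$, we may replace the $\wt F_i$ by their projections to $\mathcal Z_d$. This factor is an inverse limit of nilsystems \cite{HK05}. By approximation we may therefore assume that the $\wt F_i$ are continuous functions on a nilsystem $X$. For large $m$, the value $1_E(n)$ is a function of $\fl{\ff(n)}\bmod m$. Convergence now follows from the first part of the proof, applied to $X^k\times(\Z/m\Z)^k$.
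\end{proof}

\begin{proof}[Proof of Theorem \ref{D}(ii)]
To verify the hypothesis of Conjecture \ref{conj2}, we must show that the averages of $e(\theta n+\theta_3\fl{f_3(n)})$ converge for $\theta\in\R$ and $\theta_3\in[0,1)$. This is clear if $\theta_3=0$. Otherwise write the sequence as
\[
e(\theta n+\theta_3f_3(n))\,e(-\theta_3\{f_3(n)\}).
\]
Since $f_3(n)$ is uniformly distributed mod $1$, the second factor can be approximated on average by trigonometric polynomials in $f_3(n)$. This leaves the sequences $e(\theta n+cf_3(n))$ with $c\in\theta_3+\Z$, so $c\neq0$. One of the coefficients $2c$ and $2\sqrt2\,c$ is irrational, so their averages tend to $0$ by Theorem \ref{bosh}.

Now let $\alpha=-1/\sqrt2$, and consider the nilsystem
\[
T(x,y,j)=(x+\alpha,\ y+2x+\alpha,\ j+1)\qquad\text{on }\T^2\times\Z/2\Z .
\]
Then $T^n(x,y,j)=(x+n\alpha,\,y+2nx+n^2\alpha,\,j+n)$. Take $F_1=e(-2y)$, $F_2=e(y)$ and $F_3=(-1)^j$. Put $z_n=\sqrt2\,n^2+\log n$ and $\psi(z)=(-1)^{\fl{2z}}e(-z)$. The summand in \eqref{mea} equals
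\[
(-1)^je(-y)\,e(-\sqrt2\,n^2)\,(-1)^{\fl{2z_n}}=(-1)^je(-y)\,\psi(z_n)\,n^{2\pi i}.
\]
The function $\psi$ is $1$-periodic and Riemann integrable, with integral $2/(\pi i)$, and $(z_n)$ is uniformly distributed mod $1$. By partial summation, \eqref{mea} equals
\[
(-1)^je(-y)\Big(\frac2{\pi i}\cdot\frac{N^{2\pi i}}{1+2\pi i}+o(1)\Big).
\]
This diverges at every point and in $L^2$.
\end{proof}

\appendix
\section{Appendix: polynomial growth is necessary}

Let $\log_m$ denote the $m$-fold iterated logarithm. The idea of perturbing a differentially transcendental germ without leaving the class of Hardy fields is due to Boshernitzan; see \cite{Bos86,Bos94}.

\begin{Proposition}\label{sharp}
Let $m\in\N$ and let $X=G/\Gamma$ be the Heisenberg nilmanifold. There are commuting $a,b\in G$, and a Hardy field containing $t$ and a function $f\ll t^{\log_mt}$, such that $(a^nb^{f(n)}\Gamma)$ is not dense in $X$, although its projection to the maximal factor torus is uniformly distributed.
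\end{Proposition}

\begin{proof}
Let $\mathcal K$ be the ring of Laurent polynomials in $\log_1t,\ldots,\log_mt$ whose coefficients are real germs meromorphic at $\infty$. It is closed under differentiation. Each non-zero element is asymptotic to a constant times a monomial in $t,\log_1t,\ldots,\log_mt$, so its absolute value eventually lies between $t^{-C}$ and $t^C$ for some $C$.

Let $f_0(t)=t^{\log_mt}\,\Gamma_{\mathrm E}(1+1/t)$, where $\Gamma_{\mathrm E}$ is Euler's gamma function. Then $f_0^{(i)}/f_0\in\mathcal K$ for all $i$. By H\"older's theorem, $\Gamma_{\mathrm E}(1+1/t)$ satisfies no algebraic differential equation over $\R(t)$. The function $t^{\log_mt}$ does satisfy one, so $f_0$ does not.

Let $f=f_0+\phi$, where $\phi$ is smooth and bounded and each of its derivatives is bounded. Let $R$ be a polynomial of degree $d\ge1$ with coefficients in $\R[t]$, and let $R_d$ be its homogeneous part of degree $d$. Then $R_d(f_0,f_0',\ldots)=\kappa f_0^d$ with $\kappa\in\mathcal K\setminus\{0\}$, and for some $C$,
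\[
R(f,f',\ldots)=\kappa f_0^d+O(t^Cf_0^{d-1}).
\]
Since $f_0$ grows faster than every power of $t$, this function has no zeros on some half-line. Hence $\R(t,f,f',\ldots)$ is a Hardy field.

Let $a$ project to $(\sqrt2,\sqrt3)\in\T^2$, and let $b$ generate $Z(G)\cap\Gamma$. Let $U_1,U_2\in\g$ project to the standard basis of $\R^2$. The set $\Omega=\{\exp(xU_1+yU_2)\Gamma:0\le x,y\le1\}$ is closed and null, and it meets every orbit of $b^\R$. For all large $n$ choose $\theta_n\in[0,1)$ with $a^nb^{f_0(n)+\theta_n}\Gamma\in\Omega$. Take $\phi(t)=\sum_n\theta_n\psi(t-n)$, where $\psi$ is smooth, supported in $(-\frac12,\frac12)$, and $\psi(0)=1$. Then $a^nb^{f(n)}\Gamma\in\Omega$ for all large $n$, while its projection to $\T^2$ is $(n\sqrt2,n\sqrt3)$.
\end{proof}

\end{document}
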